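\documentclass{amsart}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[K\"ahler-Ricci flow on fiber spaces]{The K\"ahler-Ricci flow on K\"ahler fiber spaces: positivity past singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\to Y$ be a fiber space of compact K\"ahler manifolds. Starting from a K\"ahler metric on $X$, we run the K\"ahler-Ricci flow on each smooth fiber and continue it weakly past its singular times. We prove that, for as long as they exist, these flows define closed positive currents on $X$. No projectivity or rationality is assumed. We give applications to relative adjoint classes and to canonical currents.
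\end{abstract}
\maketitle

\section{Introduction}

The K\"ahler-Ricci flow on a compact K\"ahler manifold becomes singular when the evolving class leaves the K\"ahler cone. It can be continued on the same manifold, as a flow of currents, until the class ceases to be big.

We recall the definition. Let $M$ be a compact K\"ahler manifold of dimension $d$, with a K\"ahler form $\theta_0$, a smooth closed real $(1,1)$ form $\eta$ and a smooth volume form $dV$. Put $\theta_t=\theta_0+t\eta$ and $dd^c=\sqrt{-1}\partial\overline\partial$, and consider
\begin{equation}\label{flow}
(\theta_t+dd^cu)^d=e^{\dot u}dV,\qquad u(\cdot,0)=0,
\end{equation}
on the interval $[0,T)$ where $[\theta_t]$ is big. A \emph{subsolution} is an upper semicontinuous function $v:M\times[0,T)\to[-\infty,\infty)$ with $v(\cdot,0)\le0$ and the following property: if a smooth function $q$ touches $v$ from above at a point with $t>0$, then $\theta_t+dd^cq\ge0$ and $(\theta_t+dd^cq)^d\ge e^{\dot q}dV$ there. The \emph{weak solution} is the largest subsolution (see \cite{EGZ,To} for this viscosity framework, and Proposition \ref{est} below). When $\eta=-\Ric(dV)$, the currents $\theta_t+dd^cu_t$ form the \emph{weak K\"ahler-Ricci flow} starting at $\theta_0$.

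Now let $\pi:X\to Y$ be a surjective holomorphic map with connected fibers between compact connected K\"ahler manifolds, with $\dim Y=m$ and $\dim X=N=n+m$, where $m,n\ge1$. Fix K\"ahler forms $\omega$ on $X$ and $\omega_Y$ on $Y$, and set
\[
\gamma=\pi^*\omega_Y,\qquad \theta_t=\omega+t(-\Ric\omega+\pi^*\Ric\omega_Y).
\]
Omitting factors of $2\pi$, we write $[\theta_t]=[\omega]+tK_{X/Y}$. On a smooth fiber $X_y$ we have the volume form $\mu_y=\omega^N/\gamma^m$. Let $\varphi_y$ be the weak solution of
\begin{equation}\label{fiberflow}
(\theta_t|_{X_y}+dd^c\varphi_y)^n=e^{\dot\varphi_y}\mu_y,\qquad \varphi_y(\cdot,0)=0,
\end{equation}
defined for $0\le t<T_y$. It is a potential for the weak K\"ahler-Ricci flow starting at $\omega|_{X_y}$. The functions $\varphi_y(\cdot,t)$ fit together to a function $\varphi_t$. The question is whether $\theta_t+dd^c\varphi_t$ is positive in all directions, and not only along the fibers.

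The stationary version of this question has a long history. Schumacher \cite{Sc} proved positivity for fiberwise K\"ahler-Einstein metrics on canonically polarized manifolds. P\u aun \cite{Pa} treated twisted metrics in adjoint classes which are K\"ahler on the fibers, and Guenancia \cite{Gu} allowed conic singularities. Cao, Guenancia and P\u aun \cite{CGP} treated fibers of general type, using a Zariski decomposition supplied by the minimal model program.

For smooth flows, preservation of positivity was proved by Berman \cite{Be}. Boucksom and Tsuji \cite{BT} announced a result for weak flows on polarized projective families, based on Bergman kernels, and proposed its extension to K\"ahler families. Neither method applies to a transcendental class after the first singular time. There is no smooth flow on which to use the maximum principle, and no line bundle from which to build Bergman kernels.

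Our main result settles the question for all fiber spaces of compact K\"ahler manifolds.

\begin{thm}[Main Theorem]\label{main}
Let $\pi:X\to Y$ and $\omega$ be as above, and let
\[
T=\sup\{t>0 \mid [\omega]+tK_{X/Y}\text{ is big}\}\in(0,\infty].
\]
Then $T_y=T$ for almost every $y\in Y$. For each $t<T$ there is a $\theta_t$-plurisubharmonic function $\Phi_t$ on $X$ which equals $\varphi_t$ on almost every fiber. Thus
\[
\omega_t=\theta_t+dd^c\Phi_t
\]
is a closed positive current on all of $X$, and its restriction to almost every fiber is the weak K\"ahler-Ricci flow of that fiber.
\end{thm}

The current $\omega_t$ does not depend on $\omega_Y$. Indeed, replacing $\omega_Y^m$ by $e^f\omega_Y^m$ adds $t\pi^*f$ to $\varphi_t$ and subtracts $t\,dd^c\pi^*f$ from $\theta_t$. Note that we assume $X$ compact and make no assertion about special fibers; see Section \ref{sect:q}.

We obtain $\varphi_t$ as a limit of weak flows on $X$ itself, with the base made very large. Positivity then comes from a sharp form of the parabolic Schwarz lemma of Song and Tian \cite{ST1}. The difficulty is to prove this lemma past the singular times. We show that the relevant quantity grows no faster than $1/\ve$ times a barrier function whose flux into the singular set is $o(\ve)$. The flux estimate uses the differentiability of the volume on the big cone, recently established by Tosatti \cite{Tos}. We do not use the minimal model program.

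The theorem has the following consequences.

\begin{cor}\label{cor}
Let $\pi:X\to Y$ be as above.
\begin{enumerate}
\item[(a)] Let $\xi$ be a nef $(1,1)$ class on $X$. If $K_{X_y}+\xi|_{X_y}$ is pseudoeffective for all $y$ in a set of positive measure, then $K_{X/Y}+\xi$ is pseudoeffective.
\item[(b)] Suppose that for almost every $y$ we have $T_y=\infty$, and that the weak K\"ahler-Ricci flow on $X_y$, divided by $t$, converges weakly to a current $\omega_{\infty,y}$. Then there is a closed positive current in $K_{X/Y}$ whose restriction to almost every fiber is $\omega_{\infty,y}$.
\end{enumerate}
\end{cor}

For earlier results of type (a), see \cite{Pa,Gu,HP}. By Song and Tian \cite{ST2}, part (b) applies to fibers with semiample canonical bundle, where $\omega_{\infty,y}$ is the pullback of the twisted K\"ahler-Einstein current on the canonical model.

In Section \ref{sect:est} we prove a second order estimate for the weak flow, keeping track of its dependence on the barrier. Section \ref{sect:schwarz} contains the Schwarz lemma. The main theorem and its corollary are proved in Section \ref{sect:main}, and we end with some questions.

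\section{The Second Order Estimate}\label{sect:est}

In this section and the next we consider the general equation (\ref{flow}). Fix a K\"ahler form $\omega$ on $M$ and a finite time $T_0<T$. The letter $C$ denotes constants depending only on $M,\omega,\theta_0,\eta,dV$ and $T_0$. We write $V_t$ for the largest nonpositive $\theta_t$-plurisubharmonic (psh) function.

A \emph{barrier} is a triple $(\psi,\ve,t_1)$ with $0<\ve\le1$ and $0<t_1\le T_0$. Here $\psi\le0$ is quasi-psh, is smooth outside a proper analytic set $Z$, tends to $-\infty$ along $Z$, and satisfies
\begin{equation}\label{barrier}
\theta_t+t\,dd^c\psi\ge\ve\omega\qquad\text{for }0\le t\le t_1.
\end{equation}
We interpret $t\psi$ as $0$ at $t=0$. Barriers exist for every $t_1$, by Demailly's regularization \cite{De} applied to a K\"ahler current in $[\theta_{t_1}]$. Constants $C_\ve$ may also depend on the barrier.

\begin{prop}\label{est}
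The weak solution $u$ of (\ref{flow}) exists, and on $[0,T_0)$ it has the following properties.
\begin{enumerate}
\item[(i)] $\Omega_t=\theta_t+dd^cu_t$ is a positive current and $V_t-C\le u_t\le V_t+C$.
\item[(ii)] For any barrier, $u$ is continuous on $(M\setminus Z)\times[0,t_1)$. For $t>0$ it is a smooth solution there, with $\Omega_t>0$, $\dot u\le C$ and $\ddot u\le C$. Moreover, if $w=u-t\psi+C_0$, with $C_0$ chosen by (i) so that $w\ge1$, then
\begin{equation}\label{growth}
|\dot u|\le\frac C\ve w+C_\ve,\qquad \log\tr_{\Omega_t}\omega\le\frac C\ve w+C_\ve.
\end{equation}
\item[(iii)] $u$ is the decreasing limit, as $\delta\downarrow0$, of smooth functions $u_\delta$ with $u_\delta(\cdot,0)=0$, for which there are smooth Hermitian metrics $\Omega_\delta$ satisfying
\[
\Omega_\delta\ge\theta_t+dd^cu_\delta,\qquad \Omega_\delta^d=e^{\dot u_\delta}dV.
\]
\end{enumerate}
\end{prop}

\begin{proof}
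For small $\delta>0$ we solve
\begin{equation}\label{approx}
\Omega^d=e^{\dot u}dV,\qquad \Omega:=\theta_t+dd^cu-\delta\dot u\,\omega>0,\qquad u(\cdot,0)=0.
\end{equation}
Real equations with the time derivative placed inside the determinant in this way go back to Krylov \cite{Kr}. We omit the subscript $\delta$ until the last step.

\emph{Step 1: time derivatives.} For any real $(1,1)$ form $a$ at a point $x$, there is a unique number $s=F_\delta(x,a)$ such that $a-\delta s\omega>0$ and $(a-\delta s\omega)^d=e^sdV$. The function $F_\delta$ is smooth and elliptic. It is concave in $a$ because $\log\det$ is concave. So (\ref{approx}) is the parabolic equation $\dot u=F_\delta(x,\theta_t+dd^cu)$, and it has a smooth solution for a short time. Put
\[
\tau=\tr_\Omega\omega,\qquad L=(1+\delta\tau)\partial_t-\tr_\Omega dd^c.
\]
Differentiating in $t$ gives
\begin{equation}\label{time}
L\dot u=\tr_\Omega\eta,\qquad L\ddot u=-|\dot\Omega|_\Omega^2\le0.
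\end{equation}
As $\delta\to0$, the initial values of $\dot u$ and $\ddot u$ converge to those for (\ref{flow}). Hence $\ddot u\le C$. Multiplying $dV$ by a constant changes the solution of (\ref{flow}) by a multiple of $t$. Choosing this constant large, we may assume that $\dot u\le0$, and so $u\le0$, up to time $T_0$ for all small $\delta$. Since $L(t/\delta)\ge\tau$, the first equation in (\ref{time}) gives
\begin{equation}\label{deltau}
\delta|\dot u|\le C.
\end{equation}

\emph{Step 2: existence up to time $T_0$.} Let $a=\theta_t+dd^cu$ and $S=\tr_\omega a+C_1$. By (\ref{deltau}) we can choose $C_1$ so that
\[
\tr_\omega\Omega+1+4\delta|\dot u|\le S\le\tr_\omega\Omega+C_1.
\]
We follow the calculation of Aubin and Yau \cite{Y}. Choose normal coordinates for $\omega$ in which $\Omega$ is diagonal with entries $\lambda_i$. Apply $\Delta_\omega$ to the logarithm of (\ref{approx}), and commute derivatives of the closed form $a$. The result is
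\[
(1+\delta\tau)\Delta_\omega\dot u\le\tr_\Omega dd^cS+CS\tau-\sum_{i,j,k}\frac{|\nabla_k\Omega_{i\bar j}|^2}{\lambda_i\lambda_j},
\]
where constants have been absorbed using $S\tau\ge1$. Closedness of $a$ also gives $\sum_k\nabla_k\Omega_{i\bar k}=S_i-\delta\dot u_i$. Keep only the terms with $j=k$ and use the Cauchy-Schwarz inequality. As $\dot S=\tr_\omega\eta+\Delta_\omega\dot u$, we obtain
\begin{equation}\label{LS}
LS\le CS\tau-\frac{|\partial S-\delta\,\partial\dot u|^2}{S}.
\end{equation}
Here and below, norms are taken with respect to $\Omega$.

In particular $S\le Ce^{Ct/\delta}$. Together with (\ref{deltau}), this shows that for fixed $\delta$ the metrics $\Omega$ are uniformly equivalent to $\omega$. The complex version of the parabolic Evans-Krylov theorem (see \cite{Ch}) and the Schauder estimates now give a smooth solution on $[0,T_0]$.

\emph{Step 3: a lower bound.} Fix $t_0\in(0,T_0]$ and let
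\[
v=\frac t{t_0}V_{t_0}+d\int_0^t\log(1-s/t_0)\,ds-C_2t.
\]
Suppose $v-u$ has a positive maximum on $M\times[0,t']$ for some $t'<t_0$. At that point $t>0$ and
\[
\Omega\ge\theta_t+dd^cu\ge(1-t/t_0)\theta_0,\qquad \dot u\le\dot v\le d\log(1-t/t_0)-C_2.
\]
This contradicts (\ref{approx}) if $C_2$ is large. Letting $t\to t_0$ gives $u_{t_0}\ge V_{t_0}-C$. Since $t\psi\le V_t$ for any barrier, we have $w=u-t\psi+C_0\ge1$ for a uniform $C_0$.

\emph{Step 4: estimates independent of $\delta$.} We use the barrier in the manner of Tsuji \cite{Ts}. On $M\setminus Z$,
\begin{equation}\label{Lw}
Lw=\dot u-d-(1+\delta\tau)\psi+\tr_\Omega(\theta_t+t\,dd^c\psi)\ge\frac\ve2\tau-C_\ve,
\end{equation}
because $\dot u\ge-d\log\tau-C$ by the arithmetic-geometric mean inequality. Let $A=C_3/\ve$, with $C_3$ large, and consider
\[
Q=\log S-Aw+\frac1w+\delta^2\dot u^2.
\]
The term $1/w$ is a device of Phong and Sturm \cite{PS}. The function $Q$ is upper semicontinuous on $M\times[0,t_1]$ and bounded at $t=0$. Suppose its maximum is attained at a positive time, and hence outside $Z$. At that point,
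\[
\frac{\partial S}S=(A+w^{-2})\partial w-2\delta^2\dot u\,\partial\dot u.
\]
Using (\ref{LS}) and $S\ge4\delta|\dot u|$, we get
\[
L\log S\le C\tau+\frac{2\delta|\partial S||\partial\dot u|}{S^2}
\le C\tau+2\delta^2|\partial\dot u|^2+\frac{(A+1)^2}{S^2}|\partial w|^2.
\]
From (\ref{time}) and (\ref{deltau}) we have $L(\delta^2\dot u^2)\le C\tau-2\delta^2|\partial\dot u|^2$. Therefore
\[
0\le LQ\le\Big(C-\frac{A\ve}2\Big)\tau+C_\ve+\Big(\frac{(A+1)^2}{S^2}-\frac2{w^3}\Big)|\partial w|^2.
\]
If $S^2\le(A+1)^2w^3$ at this point, then $Q\le C_\ve$ directly. Otherwise $\tau\le C_\ve$, provided $C_3\ge2(C+1)$. Then $\tr_\omega\Omega\le C\tau^{d-1}e^{\dot u}\le C_\ve$, and again $Q\le C_\ve$. Thus
\[
\log S\le Aw+C_\ve
\]
everywhere. Similarly, (\ref{time}) and (\ref{Lw}) give $L(\dot u+Aw)\ge\tau-C_\ve$. At a minimum of $\dot u+Aw$ with $t>0$ we have $\tau\le C_\ve$, and so $\dot u\ge-C_\ve$. Hence $\dot u\ge-Aw-C_\ve$ everywhere. Since $\tau\le CS^{d-1}e^{-\dot u}$, both estimates in (\ref{growth}) hold for $u_\delta$ and $\Omega_\delta$, uniformly in $\delta$.

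\emph{Step 5: the limit.} Since $\dot u_\delta\le0$, the maximum principle shows that $u_\delta$ decreases as $\delta\downarrow0$. Call the limit $u$. By Step 4 and the local higher order estimates, the convergence is smooth on compact subsets of $(M\setminus Z)\times(0,t_1)$. This gives (ii) and (iii). By (\ref{deltau}) and Step 3, $u_t$ is quasi-psh. It is $\theta_t$-psh outside an analytic set, and hence everywhere. This gives (i).

Suppose $q$ touches $u$ from above at a point with $t>0$. After the usual perturbation making the contact strict, $u_\delta-q$ has local maxima converging to that point. At these maxima $\dot q=\dot u_\delta$ and $\theta_t+dd^cq-\delta\dot q\,\omega\ge\Omega_\delta$. Passing to the limit shows that $u$ is a subsolution.

Conversely, let $v$ be any subsolution on $[0,T')$ with $T'\le T_0$, and let $\kappa>0$. At a positive maximum of $v-u_\delta-\kappa/(T'-t)$ we would have
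\[
0\le\theta_t+dd^cu_\delta\le\Omega_\delta\quad\text{and}\quad(\theta_t+dd^cu_\delta)^d>e^{\dot u_\delta}dV,
\]
which is impossible. So $v\le u$. Thus $u$ is the largest subsolution, and the solutions obtained for different $T_0$ agree.
\end{proof}

For small $t_1$ we may take $\psi=0$. Hence $u$ agrees with the classical solution for a short time.

\section{The Schwarz Lemma}\label{sect:schwarz}

We first list the facts about volumes that we need. All products of currents are non-pluripolar products \cite{BEGZ}. For currents which are smooth outside an analytic set, their masses are ordinary integrals over the complement of that set.

\begin{enumerate}
\item[(V1)] The volume is continuous on $H^{1,1}(M,\mathbb R)$ and positive exactly on the big cone. For $\alpha$ big, $\vol(\alpha)$ is the supremum of $\int P^d$ over K\"ahler currents $P\in\alpha$ with analytic singularities, smooth outside their poles \cite{Bo}. If $P\in\alpha$ is positive with minimal singularities, then $\int P^d=\vol(\alpha)$. The class $\langle\alpha^{d-1}\rangle$ of $P^{d-1}$ then depends only on $\alpha$, and is continuous on the big cone \cite{BEGZ}.
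\item[(V2)] (Tosatti \cite{Tos}; see Witt Nystr\"om \cite{WN} for the projective case.) For $\alpha$ big and any $\xi\in H^{1,1}(M,\mathbb R)$,
\[
\vol(\alpha+s\xi)=\vol(\alpha)+s\,d\,\langle\alpha^{d-1}\rangle\cdot\xi+o(s)\qquad\text{as }s\to0.
\]
In particular, $\langle\alpha^{d-1}\rangle\cdot\alpha=\vol(\alpha)$.
\item[(V3)] For closed positive $(1,1)$ currents $P_j$, the mass $\int P_1\wedge\dots\wedge P_d$ does not decrease when a factor is replaced by a less singular positive current in its class \cite{DDL1}. This mass is at least $\prod_j(\int P_j^d)^{1/d}$ \cite{DDL2}.
\item[(V4)] Let $[\theta]$ be big, and let $V$ be the largest nonpositive $\theta$-psh function. Suppose $v$ is $\theta$-psh and $\int(\theta+dd^cv)^d=\vol([\theta])$. Then for each $\kappa\in(0,1)$ there is a $\theta$-psh function $\rho$, with $\sup\rho=0$, such that $v\ge V+\kappa\rho-O(1)$. This is a case of \cite[Lemma 4.3]{DDL3}.
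\end{enumerate}

\begin{prop}\label{schwarz}
Let $\pi:M\to Y$ be a holomorphic map to a K\"ahler manifold $(Y,\omega_Y)$ of dimension $m$, and let $\gamma=\pi^*\omega_Y$. Let $K(y)$ be the maximum absolute value of the bisectional curvature at $y$. Suppose that
\[
\eta=-\Ric(dV)+\pi^*\sigma,\qquad \sigma\ge mK\omega_Y,\qquad \theta_0\ge R\gamma,
\]
for a smooth closed $(1,1)$ form $\sigma$ on $Y$ and a constant $R>0$. Then the weak solution of (\ref{flow}) satisfies $\Omega_t\ge R\gamma$ for all $t<T$.
\end{prop}

\begin{proof}
We work on $[0,T_0)$ and write $\Delta=\tr_{\Omega_t}dd^c$. Where the flow is smooth, it satisfies $\partial_t\Omega_t=-\Ric\Omega_t+\pi^*\sigma$. Let $h$ be the largest eigenvalue of $\gamma$ with respect to $\Omega_t$, and put
\[
g=\log\max(Rh,1).
\]
It is enough to show that $g=0$, since the part of $\Omega_t$ carried by an analytic set is positive.

We claim first that on the smooth region,
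\begin{equation}\label{subsol}
(\partial_t-\Delta)g\le0
\end{equation}
in the sense of distributions. Note that $h$ is the maximum of $|\pi^*\zeta|^2_{\Omega_t}/|\zeta|^2_{\omega_Y}$ over nonzero $(1,0)$ covectors $\zeta$ on $Y$. At a point where $h>0$, choose normal coordinates on $Y$ so that $\zeta=dy^1$ attains this maximum. Let $e$ be the unit vector dual to $\pi^*\zeta$, so that $\gamma(e,\bar e)=h$. The Bochner formula for the holomorphic form $\pi^*\zeta$ gives, at this point,
\[
(\partial_t-\Delta)\log\frac{|\pi^*\zeta|^2_{\Omega_t}}{|\zeta|^2_{\omega_Y}}
\le-\pi^*\sigma(e,\bar e)+K\tr_{\Omega_t}\gamma\le-mKh+mKh=0.
\]
The function on the left touches $\log h$ from below. Points with $g=0$ are minima of $g$. So (\ref{subsol}) holds wherever $g$ is twice differentiable. Since $g$ is locally semiconvex, the claim follows.

Now put $G(t)=\int_Mg\,\Omega_t^d$. It is bounded, by (\ref{growth}) and the upper bound for $\dot u$. It vanishes for small $t$, when the flow is classical. We will show that for every $t_0\in(0,T_0)$ and $\nu>0$ there is an open interval around $t_0$ in which
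\begin{equation}\label{gronwall}
G(t'')-G(t')\le C\int_{t'}^{t''}G\,dt+\nu(t''-t')\qquad\text{for }t'<t''.
\end{equation}
By compactness, (\ref{gronwall}) then holds for all $t'<t''$ in $(0,T_0)$. Letting $\nu\to0$ and applying Gronwall's inequality gives $G=0$, as required.

Let $\alpha_t=[\theta_t]$ and let $\ve>0$ be small. By (V1) there is $\psi\le0$, with analytic singularities along a set $Z$, such that
\[
P:=\theta_{t_0}+t_0\,dd^c\psi\ge\ve\omega,\qquad \int(P-\ve\omega)^d\ge\vol(\alpha_{t_0}-\ve[\omega])-\ve^2.
\]
Put $P_t=\theta_t+t\,dd^c\psi=(t/t_0)P+(1-t/t_0)\theta_0$. Then $(\psi,\ve/2,t_1)$ is a barrier for some $t_1>t_0$. Let $w$ be the corresponding function in Proposition \ref{est}. Since $R\gamma\le C\omega$,
\begin{equation}\label{gw}
0\le g\le\frac C\ve w+C_\ve.
\end{equation}
For small $\kappa>0$, the function $(1-\kappa)t\psi$ is still $\theta_t$-psh for $t\le t_1$. Hence $w\ge\kappa t|\psi|$, and $w\to\infty$ along $Z$, uniformly for $t$ near $t_0$.

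Consider the flux
\[
\mathcal F(t)=\int_{M\setminus Z}\Delta w\,\Omega_t^d=d\Big(\vol(\alpha_t)-\int P_t\wedge\Omega_t^{d-1}\Big).
\]
The first integral converges absolutely, with a bound uniform in $t$, since $\Omega_t$ and $P_t$ are positive. We have $P_t\ge(1-C_\ve|t-t_0|)P$. By (V3),
\[
\int P\wedge\Omega_t^{d-1}\ge\ve\langle\alpha_t^{d-1}\rangle\cdot[\omega]
+\vol(\alpha_t)^{\frac{d-1}d}\big(\vol(\alpha_{t_0}-\ve[\omega])-\ve^2\big)^{\frac1d}.
\]
The right side is continuous in $t$. By (V2), at $t=t_0$ it equals $\vol(\alpha_{t_0})+o(\ve)$. Therefore
\begin{equation}\label{flux}
\limsup_{t\to t_0}\mathcal F(t)\le o(\ve)\qquad\text{as }\ve\to0.
\end{equation}

Let $\chi(s)=\max(1-s,0)^3$. For large $\ell$, the function $\chi(w/\ell)$ has compact support in $M\setminus Z$. Test (\ref{subsol}) against it, using $\partial_t\Omega_t^d=\ddot u\,\Omega_t^d\le C\Omega_t^d$:
\[
\Big[\int g\chi\,\Omega_t^d\Big]_{t'}^{t''}\le\int_{t'}^{t''}\!\!\int g\Big(C\chi+\frac{\chi'}\ell(\dot w+\Delta w)+\frac{\chi''}{\ell^2}|\partial w|^2\Big)\Omega_t^d\,dt.
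\]
Here $\chi,\chi',\chi''$ are evaluated at $w/\ell$. By (\ref{gw}), $g\chi'/\ell$ is bounded, and it tends to zero pointwise as $\ell\to\infty$. Both $\Delta w$ and $\dot w=\dot u-\psi$ are integrable with respect to $\Omega_t^d\,dt$. So the middle term tends to zero. For the last term, (\ref{gw}) and integration by parts give
\[
\int g\frac{\chi''}{\ell^2}|\partial w|^2\,\Omega_t^d
\le\Big(\frac C\ve+\frac{C_\ve}\ell\Big)\int(-\chi')\Delta w\,\Omega_t^d
\longrightarrow\frac{3C}\ve\mathcal F(t).
\]
By dominated convergence,
\[
G(t'')-G(t')\le C\int_{t'}^{t''}G\,dt+\frac{3C}\ve\int_{t'}^{t''}\mathcal F\,dt.
\]
The constant $C$ does not depend on $\ve$ or $\psi$. In view of (\ref{flux}), we obtain (\ref{gronwall}) by first taking $\ve$ small and then shrinking the interval.
\end{proof}

\section{Proof of the Main Theorem}\label{sect:main}

We return to the notation of Theorem \ref{main}. Fix a point $y_0\in Y$. By cutting off the higher order terms of a local potential, we may choose $\omega_Y$ equal to $dd^c|y|^2$ on a coordinate ball $B=\{|y|<r\}$ centered at $y_0$. Let $f$ be a smooth convex nondecreasing function which is constant near $0$, with $f(s)=s$ for $s\ge r^2/2$. Define
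\[
\beta=\Lambda\,dd^cf(|y|^2)\ \text{ on }B,\qquad \beta=\Lambda\omega_Y\ \text{ outside }B.
\]
Then $\beta$ is closed, semipositive, and zero near $y_0$. Since $\omega_Y$ is flat on $B$, for large $\Lambda$ we have $\Ric\omega_Y+\beta\ge mK\omega_Y$ on all of $Y$. Put
\[
\theta_t'=\theta_t+t\pi^*\beta,\qquad T'=\sup\{t \mid [\theta'_t]\text{ is big}\},\qquad b=\binom Nm.
\]
The forms $\theta_t'$ and $\theta_t$ have the same restriction to each fiber.

For a positive integer $R$, let $u^R$ be the weak solution on $X$ of
\begin{equation}\label{total}
(\theta_t'+R\gamma+dd^cu^R)^N=e^{\dot u^R}\,bR^m\omega^N,\qquad u^R(\cdot,0)=0.
\end{equation}
Proposition \ref{schwarz}, with $\sigma=\Ric\omega_Y+\beta$, shows that
\begin{equation}\label{pos}
\Theta^R_t:=\theta'_t+dd^cu^R_t\ge0
\end{equation}
as long as $[\theta_t'+R\gamma]$ is big. Since $\theta'_0$ is K\"ahler, it follows that every $u^R$ has existence time exactly $T'$. Let $V'_t$ be the largest nonpositive $\theta_t'$-psh function. By (\ref{pos}) and Proposition \ref{est}(i), for each $R$,
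\begin{equation}\label{minsing}
u^R_t=V_t'+O(1),
\end{equation}
locally uniformly for $t\in[0,T')$.

\begin{lem}\label{mass}
For each $t<T'$ and almost every $y$, the class $[\theta_t]|_{X_y}$ is big and $V'_t|_{X_y}$ has full Monge-Amp\`ere mass. Moreover, $T_y=T'$ for almost every $y$.
\end{lem}

\begin{proof}
Let $\Theta=\Theta_t^1$, which is smooth outside an analytic set $Z$. By (\ref{minsing}), $\Theta+R\gamma$ has minimal singularities in its class for every $R$. The last identity in (V2) says that
\[
\int_{X\setminus Z}(\Theta+R\gamma)^{N-1}\wedge(\theta'_t-\Theta)=0.
\]
Taking the coefficient of $R^m$, and writing $\Theta_y=\Theta|_{X_y}$, we get
\begin{equation}\label{orth}
\int_Y\Big(\int_{X_y}\Theta_y^{n-1}\wedge\theta_t-\int_{X_y}\Theta_y^n\Big)\omega_Y^m=0.
\end{equation}
Suppose $X_y$ is smooth and not contained in $Z$. Then $\Theta_y$ is a K\"ahler form on $X_y\setminus Z$. So $M_y:=\int\Theta_y^n>0$, and $[\theta_t]|_{X_y}$ is big. Let $P$ be a positive current with minimal singularities in this class. Choose $c$ with $\theta_t+c\omega>0$, and use (V3) to compare $P+c\omega$ with $\theta_t+c\omega$. This gives the first inequality in
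\[
\int\Theta_y^{n-1}\wedge\theta_t\ge\int\Theta_y^{n-1}\wedge P\ge M_y^{\frac{n-1}n}\vol([\theta_t]|_{X_y})^{\frac1n}\ge M_y,
\]
and the other two also follow from (V3). By (\ref{orth}), equality holds for almost every $y$. Thus $M_y=\vol([\theta_t]|_{X_y})$, which by (\ref{minsing}) is the first assertion.

It follows that $T_y\ge T'$ for almost every $y$, and that
\[
\vol([\theta'_t+\gamma])\ge b\int_X\Theta^n\wedge\gamma^m=b\int_Y\vol([\theta_t]|_{X_y})\,\omega_Y^m.
\]
If $T'<\infty$, the left side tends to zero as $t\to T'$, because $T'$ is the existence time of $u^1$. By Fatou's lemma, $\vol([\theta_{T'}]|_{X_y})=0$ for almost every $y$. So $T_y=T'$ for almost every $y$.
\end{proof}

Expand the left side of (\ref{total}) as $(\Theta^R_t+R\gamma)^N$. By (\ref{pos}) every term is nonnegative. Hence, wherever $u^R$ is smooth on a smooth fiber,
\begin{equation}\label{error}
E_R:=e^{\dot u^R}-\frac{(\Theta_t^R|_{X_y})^n}{\mu_y}\ge0.
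\end{equation}
The terms contributing to $E_R$ are those with fewer than $m$ factors of $\gamma$, so
\begin{equation}\label{errorint}
\int_XE_R\,\omega^N\le\frac{\vol([\theta'_t+\gamma])}{bR}.
\end{equation}
Thus $u^R$ is a supersolution of (\ref{fiberflow}) off an analytic set, and is nearly a solution when $R$ is large. We now compare it with $\varphi_y$ from both sides.

\begin{lem}\label{lower}
For almost every $y$, we have $u^R\ge\varphi_y$ on $X_y\times[0,T')$ for all $R$.
\end{lem}

\begin{proof}
We perturb one of the two functions by a scaling, a small logarithmic pole and a multiple of $t$, as in \cite[Proposition 2.2]{FLSW}. Here we must also rescale time and account for unbounded potentials.

Fix rational numbers $0<t_1<t_2<T'$. Let $\psi$ be a barrier function for $\theta'_t$ on $X$ up to time $t_2$, with poles along $Z$. It also serves for each equation (\ref{total}). Take $y$ such that $X_y$ is smooth, $X_y\not\subset Z$, $T_y=T'$, and the full mass assertion of Lemma \ref{mass} holds at all rational times. We work on $X_y$. Write $u=u^R$ and $\varphi=\varphi_y$, and let $V_t$ be the largest nonpositive $\theta_t$-psh function on $X_y$. Let $\psi_y$ be a barrier function on $X_y$ up to time $t_2$, with poles along $Z_y$.

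Fix $s>0$ with $t_1<(1-s)t_2$, and write $\tilde t=t/(1-s)$. Choose rational times $0<s_1<\dots<s_k=t_1$ such that $\theta'_{s_1}$ is K\"ahler on $X$ and $s_{j+1}\le s_j/(1-s)$. Given $\kappa\in(0,1)$, (V4) provides $\theta_{s_j}$-psh functions $\rho_j$ on $X_y$ with
\[
\sup\rho_j=0,\qquad V'_{s_j}\ge V_{s_j}+\kappa\rho_j-O(1).
\]
Both $V_t$ and $V_t'$ are concave in $t$ and vanish at $t=0$. If $s_j\le t\le s_{j+1}$, then $V_{s_i}\ge(s_i/\tilde t\,)V_{\tilde t}$ for $i=j,j+1$. Interpolating between these two times and using (\ref{minsing}), we obtain
\begin{equation}\label{dom}
u_t\ge(1-s)\varphi_{\tilde t}+\kappa\sum_j\rho_j-O(1),
\end{equation}
uniformly for $t\in[s_1,t_1]$. This also holds for $t\le s_1$, where $u$ is bounded.

Put $\rho=\kappa(\sum_j\rho_j+\psi+\psi_y)\le0$. For small $\kappa$ we have $dd^c\rho\ge-s\omega$. Consider
\[
H=(1-s)\varphi_{\tilde t}+\rho-u_t-at,\qquad a=s-n\log(1-s).
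\]
By (\ref{dom}), $H$ tends to $-\infty$ along $Z\cup Z_y$, uniformly on $[0,t_1]$. It is upper semicontinuous elsewhere and nonpositive at $t=0$. Suppose it has a positive maximum. At that point $\dot u(t)\le\dot\varphi(\tilde t)-a$. Also, up to a constant, $u_t-(1-s)\varphi_{\tilde t}$ touches $\rho$ from above there. Since $\theta_t=(1-s)\theta_{\tilde t}+s\omega$, this gives
\[
\theta_t+dd^cu_t\ge(1-s)(\theta_{\tilde t}+dd^c\varphi_{\tilde t}).
\]
Then (\ref{error}) implies $\dot u(t)\ge\dot\varphi(\tilde t)+n\log(1-s)$, a contradiction. So $H\le0$.

By compactness of normalized quasi-psh functions, $\rho\to0$ in $L^1(X_y)$ as $\kappa\to0$. Letting $\kappa\to0$ and then $s\to0$, we find $\varphi_t\le u_t$ almost everywhere on $X_y$. Both functions are quasi-psh, so this holds everywhere. Finally let $t_1\to T'$.
\end{proof}

\begin{lem}\label{conv}
For almost every $y$ and all $t<T'$, we have $u^R_t\to\varphi_t$ in $L^1(X_y)$ as $R\to\infty$ through powers of $2$.
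\end{lem}

\begin{proof}
Fix $t_1<T'$. Summing (\ref{errorint}) over powers of $2$ shows that, for almost every $y$,
\begin{equation}\label{ER}
\int_0^{t_1}\!\!\int_{X_y}E_R\,\mu_y\,dt\to0.
\end{equation}
Take such a $y$ for which Lemma \ref{lower} also holds and $X_y$ is not contained in the pole set $Z$ of a barrier beyond time $t_1$. Let $\varphi_\delta$ and $\Omega_\delta$ be the approximations of $\varphi_y$ given by Proposition \ref{est}(iii), and put $\Delta_\delta=\tr_{\Omega_\delta}dd^c$. On $X_y\setminus Z$, the arithmetic-geometric mean inequality gives
\begin{align*}
\Delta_\delta(u^R-\varphi_\delta)&\ge\tr_{\Omega_\delta}(\Theta^R_t|_{X_y})-n\\
&\ge n\big(e^{\dot u^R}-E_R\big)^{1/n}e^{-\dot\varphi_\delta/n}-n\\
&\ge\dot u^R-\dot\varphi_\delta-C_\delta E_R^{1/n},
\end{align*}
with $C_\delta$ independent of $R$. This holds on all of $X_y$ in the sense of distributions. Indeed, the part of $dd^cu^R$ carried by $Z$ is positive, and $|\dot u^R|$ is dominated by an integrable function by (\ref{growth}).

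Given $t\le t_1$, solve the adjoint equation of $\partial_t-\Delta_\delta$ backwards on $[0,t]$, with terminal value $\mu_y$. The solution is a smooth family of positive volume forms, independent of $R$. Integrating the inequality against it gives
\[
\int_{X_y}(u^R_t-\varphi_{\delta,t})\,\mu_y\le C_\delta'\int_0^{t_1}\!\!\int_{X_y}E_R^{1/n}\mu_y\,dt.
\]
The right side tends to zero by (\ref{ER}). Letting $R\to\infty$ and then $\delta\to0$, we get
\[
\limsup_{R\to\infty}\int_{X_y}u_t^R\,\mu_y\le\int_{X_y}\varphi_t\,\mu_y.
\]
Since $u^R_t\ge\varphi_t$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $t<T'$. By (\ref{pos}), the functions $u^R_t-\sup_Xu^R_t$ are $\theta'_t$-psh. Along a subsequence of the powers of $2$, they converge to a $\theta_t'$-psh function in $L^1(X)$, and in $L^1(X_y)$ for almost every $y$. By Lemma \ref{conv}, the numbers $\sup_Xu^R_t$ then have a finite limit. So there is a $\theta'_t$-psh function $\Phi_t$ which, for almost every $y$, equals $\varphi_t$ almost everywhere on $X_y$. Two quasi-psh functions that agree almost everywhere are equal, so $\Phi_t=\varphi_t$ on these fibers.

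The current $\omega_t=\theta_t+dd^c\Phi_t$ satisfies $\omega_t\ge-t\pi^*\beta$. It is therefore positive over a neighborhood of $y_0$. By Lemma \ref{mass}, $T'$ is the almost everywhere value of $T_y$, so it does not depend on $y_0$, $\omega_Y$ or $\beta$. As noted in the introduction, neither does $\omega_t$. Since $y_0$ was arbitrary, $\omega_t\ge0$ on $X$.

In particular $[\theta_t]$ is pseudoeffective for all $t<T'$. As $\theta_0$ is K\"ahler, these classes are big, and $T\ge T'$. The reverse inequality holds because $\beta\ge0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For (a), apply Theorem \ref{main} to a K\"ahler form in $\xi+\ve[\omega]$. Then $T_y>1$ on a set of positive measure, so $T>1$. Hence $K_{X/Y}+\xi+\ve[\omega]$ is big for every $\ve>0$.

For (b), we have $T=\infty$. The functions $(\Phi_t-\sup_X\Phi_t)/t$ are $(\theta_t/t)$-psh. Along a sequence $t\to\infty$ they converge in $L^1(X)$, and in $L^1(X_y)$ for almost every $y$. The limit is a potential for the required current.
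\end{proof}

\section{Further questions}\label{sect:q}

\begin{question}
Does Theorem \ref{main} hold for a proper K\"ahler family over a disc which has no K\"ahler compactification? Our proof does not cover this case, since it uses (V2) on the total space.
\end{question}

\begin{question}
Is $\Phi_t=\varphi_t$ on \emph{every} smooth fiber? This would be a transcendental analogue of the extension theorems behind the invariance of plurigenera. The averaging in Lemma \ref{mass} gives no information on a particular fiber.
\end{question}

\begin{question}
Does Proposition \ref{schwarz} remain true when the flow is twisted by an arbitrary closed positive current? The twist may have poles along divisors where the flux does not vanish, so a finer estimate than (\ref{growth}) would be needed there.
\end{question}

\end{document}
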